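# Exponential equidistribution of random walks on homogeneous spaces without arithmeticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bénard and He proved effective equidistribution for Zariski-dense random walks on $G/\Lambda$, with $G$ simple, when $\Lambda$ is arithmetic and the steps have algebraic entries. We remove both assumptions. Our theorem covers every compactly supported Zariski-dense walk and every lattice, except that in the case of $\mathfrak{sl}_2(\mathbb R)$ the lattice must have algebraic traces. We also show that a lattice is arithmetic as soon as some Zariski-dense subgroup has infinitely many finite orbits on $G/\Lambda$. On $\mathbb Z^d$-covers we deduce a local limit theorem and a recurrence criterion at individual starting points, and a uniqueness theorem for stationary Radon measures.

## 1. Introduction

Let $G$ be a connected noncompact real Lie group with finite centre and simple Lie algebra $\mathfrak g$. Let $\Lambda$ be a lattice and $X=G/\Lambda$, with base point $x_0$ and Haar probability measure $m$. Distances on $X$ come from a right-invariant Riemannian metric on $G$.

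Let $\mu$ be a compactly supported probability measure on $G$ whose support generates a Zariski-dense subgroup $\Gamma_\mu$. Put
$$W_R=\{x\in X:|\Gamma_\mu x|\le R\},\qquad W=\bigcup_R W_R .$$
For $\beta\in(0,1]$, let $\mathcal W_\beta(\nu,\nu')$ be the supremum of $|\nu(f)-\nu'(f)|$ over functions with $\|f\|_{C^{0,\beta}}\le1$.

### Previous results

Benoist and Quint [BQ1, BQ2] proved that $\mu^n*\delta_x\to m$ in Cesàro average for every $x\notin W$. An exponential rate is known for almost every $x$ [P]. Bénard and He [BH1, BH2] removed the Cesàro average. They also obtained a rate for individual starting points when $\Lambda$ is arithmetic and $\mu$ is finitely supported and algebraic with respect to $\Lambda$ [BH2, Theorem 1.3]. They describe the removal of such arithmetic assumptions as a well-known open question, and compare it in [BH1] with the spectral gap problem for compact groups. The question is raised again in [BZ].

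On $\mathbb Z^d$-covers of $X$ that unfold no cusp, Bénard [B] computed the drift at every starting point. The recurrence theorems of [B] and [CG] concern almost every starting point.

### New results

Consider the condition

$(*)$ the traces of the elements of $\operatorname{Ad}\Lambda$ are algebraic numbers.

By local rigidity, $(*)$ holds for **every** lattice unless $\mathfrak g=\mathfrak{sl}_2(\mathbb R)$. Call the pair $(\Lambda,\mu)$ *exceptional* if $\Lambda$ is arithmetic and $W\ne\emptyset$. Terms involving the distance to an empty set are to be omitted below.

**Theorem 1.** *Assume $(*)$ and let $\beta\in(0,1]$. There is $A$ such that, for all $x\in X$ and $R\ge2$,*
$$\mathcal W_\beta(\mu^n*\delta_x,m)\le R^{-1}\quad\text{whenever}\quad n\ge A\log R+A\max\{|\log \operatorname{dist}(x,W_{R^A})|,\ \operatorname{dist}(x,x_0)\}.$$
*If $(\Lambda,\mu)$ is not exceptional, then $W$ is finite and there are $C,c>0$ such that, for all $x\notin W$ and all $n$,*
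$$\mathcal W_\beta(\mu^n*\delta_x,m)\le C\,\Psi(x)^Ce^{-cn},\qquad \Psi(x)=e^{\operatorname{dist}(x,x_0)}+\operatorname{dist}(x,W)^{-1}.\tag{1}$$

The next theorem does not need $(*)$. For $\Gamma=\Lambda$ it is Margulis' commensurator criterion.

**Theorem 2.** *If a Zariski-dense subgroup $\Gamma<G$ has infinitely many finite orbits on $X$, then $\Lambda$ is arithmetic.*

Now let $\Lambda\to\mathbb Z^d$ be a surjective homomorphism and $\tilde X$ the associated cover. Write $\tilde m$ for the lift of $m$ and $x\mapsto x+a$ for the deck transformations. Assume that no cusp is unfolded, which is automatic when $X$ is compact. A partition of unity then gives a Lipschitz map $\omega:\tilde X\to\mathbb R^d$ with $\omega(x+a)=\omega(x)+a$.

**Theorem 3.** *Assume $(*)$, and assume that $(\Lambda,\mu)$ is not exceptional.*

1. *There is a nondegenerate centred Gaussian density $\mathcal G$ on $\mathbb R^d$ such that, for every $f\in C_c(\tilde X)$,*
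$$n^{d/2}(\mu^n*\delta_x)(f)-\mathcal G\big(\omega(x)/\sqrt n\big)\,\tilde m(f)\longrightarrow0,$$
*uniformly for $x$ above any compact subset of $X\setminus W$. In particular, every point not above $W$ has a dense orbit.*
2. *Let $x$ be any point not above $W$. If $d\le2$, the walk from $x$ almost surely visits every nonempty open set infinitely often. If $d\ge3$, it almost surely leaves every compact set.*
3. *If $X$ is compact and $W=\emptyset$, every $\mu$-stationary Radon measure on $\tilde X$ is a multiple of $\tilde m$.*

For example, $W=\emptyset$ whenever $\Gamma_\mu$ is not discrete. Our constants come from compactness arguments and are not explicit. We do not settle Theorem 1 for Fuchsian lattices with a transcendental trace.

### Method

By [BH2], it suffices to bound the mass that the walk gives to exponentially small balls. If this bound fails, an entropy argument produces approximate finite orbits (§6).

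The main new step is to follow *pairs* of points of such an orbit. Their relative position nearly solves a linear system with coefficients in $\Lambda$, so it is nearly rational over the trace field (§5). This replaces the generators by nearby rational ones, with no Diophantine assumption on $\mu$. The product formula then shows that these rational generators fall into finitely many conjugacy classes (§4). A superrigidity argument finishes the proof (§3).

## 2. Preliminaries

Dividing $G$ by its centre replaces $X$ by a finite quotient. This does not affect arithmeticity or finiteness of orbits, and upper bounds for masses of balls lift to $X$. So, until the proof of Theorem 1, we assume that $G$ has trivial centre.

If $\mathfrak g$ has a complex structure, regard it as a Lie algebra over $\mathbb K=\mathbb C$. Otherwise put $\mathbb K=\mathbb R$. Then $\mathfrak g$ is absolutely simple, and $G$ is the identity component of $\operatorname{Aut}_{\mathbb K}\mathfrak g$. Put $D=\dim_{\mathbb K}\mathfrak g$ and $\mathcal A=\operatorname{End}_{\mathbb K}\mathfrak g$.

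Zariski density in $G$ is meant in the real sense. We use the following standard properties of a Zariski-dense subgroup.

- It is not contained in a finite union of proper subspaces of $\mathcal A$.
- It contains loxodromic elements.
- It is discrete or dense.
- Any generating set has a finite subset that generates a Zariski-dense subgroup.

Let $k\subset\mathbb K$ be the field generated by the traces of $\Lambda$ on $\mathfrak g$. Under $(*)$ it is a number field. By [V], $\Lambda$ preserves a $k$-form $\mathfrak g_k$ of $\mathfrak g$. Fix a basis of $\mathfrak g_k$ and put $G_k=G\cap \mathrm{GL}_D(k)$. Since $\operatorname{ad}\mathfrak g_k=\operatorname{ad}\mathfrak g\cap M_D(k)$, we have
$$q\in G,\quad qM_D(k)q^{-1}=M_D(k)\quad\Longrightarrow\quad q\in G_k.\tag{2}$$

Let $F$ denote $\mathbb C$ or a finite extension of some $\mathbb Q_p$. Call an embedding $\sigma:k\to F$ *exotic* unless it is the inclusion into $\mathbb C$ or its complex conjugate. We quote five results.

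**(F1) Margulis' criterion** ([M, Ch. IX], [Z, §6.1]). If $\sigma(\Lambda)$ is bounded for every exotic $\sigma$, then $k$ is a number field, and $\Lambda$ is arithmetic and commensurable with $G\cap\mathrm{GL}_D(\mathcal O_k)$. For exotic $\sigma$, the homomorphism $\sigma:\Lambda\to\mathrm{PGL}_D(F)$ has no continuous extension to $G$. If $G$ has real rank at least two, $\sigma(\Lambda)$ is bounded for every exotic $\sigma$.

**(F2) Furstenberg's lemma and its consequences** [Z, §§3.1–3.2].

- (a) Let $\mathbf H$ be a connected adjoint absolutely simple $F$-group, and let $\Delta<\mathbf H(F)$ be unbounded and Zariski dense. A $\Delta$-invariant probability measure on a rational representation of $\mathbf H$, or on its projective space, is carried by the $\mathbf H$-fixed points.
- (b) Orbits of algebraic actions over $F$ are locally closed. So are the orbits of $\mathrm{PGL}_D(F)$ on probability measures on $\mathbb P(F^D)$. The stabilizer of such a measure is compact or preserves a nonempty finite set of nonzero proper subspaces.

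**(F3) Benoist–Quint** [BQ1, Theorem 1.1, Corollary 1.2]. A $\mu$-stationary probability measure on $X$ that gives no mass to $W$ equals $m$. Distinct finite orbits of a Zariski-dense subgroup equidistribute towards $m$.

**(F4) Expansion and recurrence** ([EM]; see also [BQ1, §6] and [BH1]).

- (a) In a finite-dimensional real representation of $G$ with no nonzero fixed vector, there are $s>0$ and $n_0$ such that $\int\|gY\|^{-s}d\mu^{n_0}(g)\le\frac13\|Y\|^{-s}$ for all $Y\neq0$.
- (b) Put $Pf(x)=\int f(gx)\,d\mu(g)$. If $W$ is finite, there are $V:X\to[1,\infty]$ and constants $0<a<1$, $b$, $C$ with
$$PV\le aV+b,\qquad C^{-1}\Psi^{1/C}\le V\le C\Psi^C.$$

To obtain (b), add $\operatorname{dist}(\cdot,W)^{-s}$ to the Eskin–Margulis function, apply (a) to $\mathfrak g$, and take a weighted sum of the first few iterates. We also recall that the injectivity radius satisfies $\operatorname{inj}\ge C^{-1}\Psi^{-C}$.

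**(F5) Bénard–He** [BH2, Theorem 1.2]. Given $\beta,\kappa\in(0,1]$, there is $\varepsilon>0$ such that the following holds for small $\delta$. If a probability measure $\nu$ on $X$ satisfies $\nu(B(y,\rho))\le\rho^\kappa$ for all $y$ and all $\rho\in[\delta,\delta^\varepsilon]$, then
$$\mathcal W_\beta(\mu^n*\nu,m)\le\delta^\varepsilon+2\nu\{\operatorname{inj}\le\delta^\varepsilon\}\qquad\text{for all }n\ge|\log\delta|.$$
This holds for every lattice, and $G$ may have finite centre.

**Heights.** Suppose $k$ is a number field. For a matrix or scalar $y$ over $k$, put
$$h(y)=\sum_v n_v\log^+\|y\|_v .$$
Here $v$ runs over the places of $k$, $n_v$ is the local degree, and $\|\cdot\|_v$ is the operator norm for the maximum norm. Then $h(yz)\le h(y)+h(z)$. For $L\ge1$, a fixed rational function of numbers of height $O(L)$ has height $O(L)$. A nonzero $y\in k$ satisfies $|y|\ge e^{-h(y)}$ (Liouville). Subsets of $k$ of bounded height are finite (Northcott).

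## 3. Almost invariant measures force arithmeticity

This section does not use $(*)$. The norm of a signed measure is its total variation.

**Proposition 4.** *Let $\Gamma<G_k$ be finitely generated and Zariski dense. Let $\eta_j$ be probability measures on $G_k/\Lambda\subset X$ such that $\eta_j\to m$ weakly and $\|\gamma\eta_j-\eta_j\|\to0$ for each $\gamma\in\Gamma$. Then $\Lambda$ is arithmetic, and $\Gamma\cap\Lambda$ has finite index in $\Gamma$.*

We lift the measures to flat bundles, as is done for totally geodesic submanifolds in [BFMS] and [MM]. The use of centralizers goes back to Margulis. The minimality argument in the next lemma is a form of Zimmer's algebraic hull; compare [BF].

Let $\tau:\Lambda\to\mathrm{GL}(U)$ be a finite-dimensional representation over $F$. A *section* is a measurable map $E:G\to\mathbb P(U)$ with $E(g\lambda)=\tau(\lambda)^{-1}E(g)$, taken modulo null sets. The group $G$ acts on sections by left translation. This action is continuous for convergence in measure.

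**Lemma 5.** *If $G$ has real rank one, every section invariant under a Zariski-dense subgroup $\Gamma$ is constant.*

*Proof.* The stabilizer $\Delta$ of the section $E$ is closed and contains $\Gamma$. If $\Delta=G$ we are done, so suppose $\Delta$ is discrete.

Let $T$ be the product of a maximal connected split torus and a maximal torus of its compact centralizer. That centralizer is connected, because $G$ is adjoint of rank one. So $T$ is connected and abelian, and contains a conjugate of every loxodromic element.

Choose loxodromic elements $\gamma_i\in\Gamma$ whose axes are distinct and meet a fixed ball of the symmetric space. For example, take $a^ib$ in a Schottky subgroup $\langle a,b\rangle$. Then $\gamma_i\in u_iTu_i^{-1}$ with $(u_i)$ bounded. The stabilizer $T_i$ of $E_i=u_i^{-1}E$ in $T$ is closed and cocompact.

We claim that only finitely many groups occur among the $T_i$. Given this, one loxodromic element $t$ lies in infinitely many $T_i$. The corresponding elements $u_itu_i^{-1}\in\Delta$ are bounded and have distinct axes. This contradicts discreteness.

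To prove the claim, let $C$ be the closure of the image of $T$ in $\prod_iT/T_i$. It is a compact connected abelian group. Since $T$ is mixing on $X$, it is ergodic on $X\times C$. Let $\mathcal E$ be the set of measurable maps $G\times C\to\mathbb P(U)$ that are $\Lambda$-equivariant in the first variable and invariant under the diagonal action of $T$. The group $C$ acts on $\mathcal E$ by translating the second variable. The map $(g,c)\mapsto(c_iE_i)(g)$ belongs to $\mathcal E$, and the preimage in $T$ of its stabilizer in $C$ is $T_i$. It therefore suffices to show that the action of $C$ on $\mathcal E$ has finitely many stabilizers.

By ergodicity and (F2b), the values of any finite tuple from $\mathcal E$ lie almost everywhere in one $\mathrm{GL}(U)$-orbit. For a tuple $p$ of lines, let $\mathcal B(p)$ be the algebra of endomorphisms that preserve each line of $p$. Choose a tuple from $\mathcal E$ that minimizes $\dim\mathcal B$. Write its value at $y\in G\times C$ as $u(y)p$, with $u$ a measurable map into $\mathrm{GL}(U)$.

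Let $\Phi\in\mathcal E$. The lines $u(y)^{-1}\Phi(y)$ lie almost everywhere in one orbit of $\mathcal B(p)^\times$. By minimality they are preserved by $\mathcal B(p)$. Hence they equal a constant line $\iota(\Phi)$. Conversely, any line $\ell$ preserved by $\mathcal B(p)$ gives an element $y\mapsto u(y)\ell$ of $\mathcal E$. Thus $\iota$ is a homeomorphism from $\mathcal E$ onto a finite disjoint union $\bigsqcup_\chi\mathbb P(U_\chi)$, where the $U_\chi$ are the common eigenspaces of $\mathcal B(p)$.

For $c'\in C$ and almost every $(g,c)$,
$$\iota(c'\Phi)=u(g,c)^{-1}u(g,cc')\,\iota(\Phi).$$
Apply this to a countable dense set of $\Phi$. Since $C$ is connected, we find that it acts on each $\mathbb P(U_\chi)$ through a continuous homomorphism to $\mathrm{PGL}(U_\chi)$. If $F$ is $p$-adic, the image is trivial. If $F=\mathbb C$, the image is a compact torus, hence diagonalizable. The stabilizer of a point then depends only on which of its coordinates vanish. This proves the claim. ∎

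*Proof of Proposition 4.* Fix an exotic embedding $\sigma:k\to F$. Put $H=\mathrm{PGL}_D(F)$ and $\mathbf H=\operatorname{Aut}(\mathfrak g_k\otimes_\sigma F)^\circ$. Both $\sigma(\Gamma)$ and $\sigma(\Lambda)$ are Zariski dense in $\mathbf H$, which acts absolutely irreducibly on $F^D$.

**Step 1: $\sigma(\Gamma)$ is bounded.** Suppose it is not. Consider the bundle
$$\big(G\times\mathbb P(M_D(F))\big)/\Lambda\longrightarrow X.$$
Here $\Lambda$ multiplies both factors on the right and $\Gamma$ multiplies both on the left, in each case through $\sigma$ on the second factor. Lift $\eta_j$ by $q\Lambda\mapsto(q,[\sigma(q)])\Lambda$. The fibres are compact, so a subsequence of the lifts converges to a $\Gamma$-invariant probability measure above $m$.

Taking the image of a matrix gives a $\Gamma$-equivariant map from the bundle to the union of the Grassmannians. By (F2a) and irreducibility, the limit measure is carried by invertible matrices. Its disintegration is therefore a map $\Phi:G\to\operatorname{Prob}(H)$ with
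$$\Phi(\gamma g\lambda)=\sigma(\gamma)\Phi(g)\sigma(\lambda).$$
Choose $g\Lambda$ with law $m$, and then $u,u'$ independently with law $\Phi(g)$. The law of $u'u^{-1}$ is invariant under conjugation by $\sigma(\Gamma)$. Embed $H$ in $\operatorname{End}(M_D(F))$ by conjugation. Then (F2a) and Schur's lemma give $u'=u$ almost surely. So $\Phi(g)$ is a Dirac mass at some $\varphi(g)\in H$.

For $g'\in G$, put $\alpha(g',g\Lambda)=\varphi(g'g)\varphi(g)^{-1}$. Let $G_0$ be the set of $g'$ for which $\alpha(g',\cdot)$ is almost everywhere equal to a constant $\psi(g')$. Since translation is continuous in measure, $G_0$ is a closed subgroup and $\psi$ is a continuous homomorphism. Clearly $\Gamma\subset G_0$.

Let $\gamma\in\Gamma$ be loxodromic and let $g'$ commute with $\gamma$. Then
$$\alpha(g',\gamma x)=\sigma(\gamma)\alpha(g',x)\sigma(\gamma)^{-1}.$$
An invertible linear map that preserves a probability measure generates a bounded group on the span of its support. It is therefore an isometry for some norm on that span. Apply this to conjugation by $\sigma(\gamma)$ and the law of $\alpha(g',\cdot)$. For the resulting norm, the function $\|\alpha(g',x)-\alpha(g',x')\|$ is invariant under $\gamma\times\gamma$. By mixing it is constant, and by separability the constant is zero.

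Thus $G_0$ contains the centralizer of $\gamma$, which has positive dimension. Hence $G_0=G$, and $\psi(g)^{-1}\varphi(g)$ is almost everywhere constant. It follows that a conjugate of $\psi$ extends $\sigma|_\Lambda$, contradicting (F1).

**Step 2: $\sigma(\Lambda)$ is bounded.** By (F1) we may assume that $G$ has real rank one. By Step 1, there is a $\sigma(\Gamma)$-invariant probability measure $\kappa$ on the projective space $\mathbb P$ of row vectors. Lift $\eta_j$ to $(G\times\mathbb P)/\Lambda$ by placing the measure $\delta_q\otimes\kappa\sigma(q)$ above $q\Lambda$. These lifts are almost invariant when $\Gamma$ acts on the first factor alone. Passing to a limit and disintegrating gives
$$\Phi:G\to\operatorname{Prob}(\mathbb P),\qquad\Phi(\gamma g\lambda)=\Phi(g)\sigma(\lambda).$$
The group $\Gamma$ is ergodic on $X$. So by (F2b), $\Phi$ takes its values in a single orbit $L\backslash H$.

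Suppose $L$ is not compact. Then (F2b) gives a $\Gamma$-invariant, $\Lambda$-equivariant map from $G$ to sets of $r$ subspaces of a fixed dimension $p$, with $0<p<D$. Multiplying Plücker vectors encodes such a set as a point of $\mathbb P(\operatorname{Sym}^r\wedge^pF^D)$. By Lemma 5 the map is constant. So $\sigma(\Lambda)$ preserves a finite set of nonzero proper subspaces. This is impossible, since $\mathbf H$ is connected and irreducible.

Hence $L$ is compact. Let $B\subset L\backslash H$ be compact with nonempty interior. The function $(g,u)\mapsto1_B(\Phi(g)u^{-1})$ is a nonzero $\Gamma$-invariant vector in $L^2((G\times H)/\Lambda)$. By the Howe–Moore theorem it is $G$-invariant. It is thus a nonzero element of $L^2(H)$ that is invariant under right translation by $\sigma(\Lambda)$. So $\sigma(\Lambda)$ is bounded.

By (F1), $\Lambda$ is arithmetic and commensurable with $G\cap\mathrm{GL}_D(\mathcal O_k)$. The finitely generated group $\Gamma$ is integral at almost all finite places, and it is bounded at the others by Step 1. So a subgroup of finite index in $\Gamma$ lies in $\Lambda$. ∎

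*Proof of Theorem 2.* Passing to a subgroup and conjugating, we may assume that $\Gamma$ is finitely generated and that the coset $\Lambda$ has finite orbit. If $q\Lambda$ has finite orbit, then $\Delta=\Gamma\cap\Lambda\cap q\Lambda q^{-1}$ has finite index in $\Gamma$. Both $\Delta$ and $q^{-1}\Delta q$ span $M_D(k)$ over $k$, so $q\in G_k$ by (2). In particular $\Gamma\subset G_k$, and all finite orbits lie in $G_k/\Lambda$. By (F3), Proposition 4 applies to the uniform measures on these orbits. ∎

## 4. Bounding the height of the generators

From now on $k$ is a number field. In this section and the next, $\mathbb F$ is a free group of finite rank, and $\pi:\mathbb F\to G$ is a homomorphism with Zariski-dense image.

**Proposition 6.** *Let $\pi_j:\mathbb F\to G_k$ be homomorphisms converging to $\pi$. Let $\eta_j$ be probability measures on $G_k/\Lambda$ such that $\eta_j\to m$ and $\|\pi_j(w)\eta_j-\eta_j\|\to0$ for each $w\in\mathbb F$. Then $\Lambda$ is arithmetic and $\pi(\mathbb F)$ has a finite orbit on $X$.*

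The idea is that, if the generators have large height, most moves increase the height of any given point. This is incompatible with almost invariance. Our use of the product formula is in the spirit of [Br].

*Proof.* Put $M=D^2$. By Zariski density, we can choose inductively a set $\mathcal T\subset\mathbb F$ of $20M(M+1)$ elements, any $M$ of which are mapped by $\pi$ to a basis of $\mathcal A$. The same then holds for $\pi_j$ when $j$ is large. Fix distinct $b_1,\dots,b_M\in\mathcal T$. Let $\ell$ be three times the maximal word length in $\mathcal T$, and put
$$L_j=\max_{|w|\le\ell}h(\operatorname{tr}\pi_j(w)).$$

**Step 1: $L_j$ is bounded.** Suppose that $L=L_j\to\infty$ along a subsequence on which the maximum is attained at a fixed word $a$. In this step we write $w$ for $\pi_j(w)$. Implied constants do not depend on $j$.

Use $b_1,\dots,b_M$ as a basis of $M_D(k)$. The trace form is nondegenerate. Hence the structure constants, and the coordinates of the elements of $\mathcal T^{\pm1}$ and of the generators, are fixed rational functions of the traces above. They have height $O(L)$.

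For a place $v$, let $|z|_v$ be the maximum norm in this basis. Let $\|y\|'_v$ be the corresponding operator norm of left multiplication by $y$. For $y\in G_k$ this operator has determinant one, so $\|y\|'_v\ge1$.

There are numbers $\Delta_v\ge0$ with $\sum_v n_v\Delta_v=O(L)$ such that
$$\|t^{\pm1}\|'_v\le e^{\Delta_v},\qquad \|y^{-1}\|'_v\le e^{\Delta_v}(\|y\|'_v)^M,\qquad \|y\|'_v|z|_v\le e^{\Delta_v}\max_i|yt_iz|_v\tag{3}$$
for all $y\in G_k$, $z\in M_D(k)$, $t\in\mathcal T$, and distinct $t_1,\dots,t_M\in\mathcal T$. The first inequality follows from the height bounds, and the second from Cramer's rule. For the third, note that $y\otimes z\mapsto(yt_iz)_i$ is a linear isomorphism $M_D(k)\otimes M_D(k)\to M_D(k)^M$. Its matrix has height $O(L)$, and hence so does its inverse.

Let $E_{l1}$, for $1\le l\le D$, be the standard matrix units. For $q\in G_k$ put
$$f(q)=\sum_vn_v\log\max_l|qE_{l1}|_v.$$
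For $\lambda\in\Lambda$ we have $q\lambda E_{l1}=\sum_{i}\lambda_{il}\,qE_{i1}$. Therefore
$$|f(q\lambda)-f(q)|\le C(\lambda),\tag{4}$$
with $C(\lambda)$ independent of $q$ and $j$.

Let $y=a^p$ or $y=a^{-p}$, where $p\ge1$, and put $Y=\sum_vn_v\log\|y\|'_v$. Operator norms dominate spectral radii. Also $\operatorname{tr}a=\operatorname{tr}a^{-1}$, because $a$ preserves the Killing form. Hence $Y\ge p(L-O(1))$.

Fix $q\in G_k$. For each $v$, let $z_v$ be one of the $qE_{l1}$ of largest norm. Call $t\in\mathcal T$ *bad at $v$* if $|ytz_v|_v<e^{-\Delta_v}\|y\|'_v|z_v|_v$. By (3), fewer than $M$ elements are bad at each place, and
$$\log\frac{|t^{-1}ytz_v|_v}{|z_v|_v}\ \ge\ \begin{cases}\log\|y\|'_v-3\Delta_v&\text{if $t$ is not bad at $v$,}\\ -M\log\|y\|'_v-3\Delta_v&\text{always.}\end{cases}$$
Let $Y_t$ be the part of the sum $Y$ that comes from the places where $t$ is bad. Summing over $v$ gives
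$$f(t^{-1}ytq)-f(q)\ge Y-(M+1)Y_t-O(L),$$
with an implied constant independent of $p$. The average of $Y_t$ over $\mathcal T$ is at most $Y/(20(M+1))$. So the right side is at least $Y/2-O(L)$ for at least 90% of the elements $t$.

Fix $p$ large, independently of $j$, and consider the symmetric family of words $\Sigma=(t^{-1}a^{\pm p}t)_{t\in\mathcal T}$. We have shown that, for large $j$ and every $q$,
$$f(wq)\ge f(q)+L\quad\text{for at least 90\% of the }w\in\Sigma.\tag{5}$$

For $z\in G_k/\Lambda$, choose a representative $q_z$ of least norm in $\mathcal A$, and put $\bar f(z)=f(q_z)$. Fix a compact set $K\subset X$ with $\eta_j(K)\ge0.99$ for all $j$. For $z\in K$ and $w\in\Sigma$, we have $q_{wz}=wq_z\lambda$ with $\lambda$ in a fixed finite subset of $\Lambda$.

Choose $z$ with law $\eta_j$ and, independently, $w$ uniformly in $\Sigma$. By (4) and (5), $\bar f(wz)>\bar f(z)$ with probability at least $0.89$ for large $j$. But the involution $(w,z)\mapsto(w^{-1},wz)$ changes the law of $(w,z)$ by $o(1)$ in total variation. So $\bar f(wz)<\bar f(z)$ with probability at least $0.89-o(1)$. This is a contradiction.

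**Step 2: conclusion.** By Northcott's theorem and the convergence $\pi_j\to\pi$, we have $\operatorname{tr}\pi_j(w)=\operatorname{tr}\pi(w)$ for $|w|\le\ell$ and large $j$. Hence the linear map $\Theta_j:\pi(b_i)\mapsto\pi_j(b_i)$ is an automorphism of the algebra $\mathcal A$, and $\Theta_j\circ\pi=\pi_j$. Moreover $\Theta_j\to\mathrm{id}$.

By Zariski density, $\Theta_j$ preserves $\operatorname{ad}\mathfrak g$. It induces an automorphism $c_j$ of $\mathfrak g$ with $c_j\to\mathrm{id}$, so $c_j\in G$ for large $j$. Since $\operatorname{ad}\mathfrak g$ generates $\mathcal A$, we get $\pi_j=c_j\pi c_j^{-1}$.

Fix a large index $i$. Conjugation by $c_ic_j^{-1}$ carries $\pi_j$ to $\pi_i$, so $c_ic_j^{-1}\in G_k$ by (2). As $j\to\infty$, the measures $c_ic_j^{-1}\eta_j$ tend to $m$ and are almost invariant under the fixed group $\pi_i(\mathbb F)$. Proposition 4 applies to this conjugate of $\pi(\mathbb F)$. ∎

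## 5. A closing lemma

**Proposition 7.** *Let $\pi_j:\mathbb F\to G$ be homomorphisms converging to $\pi$, and let $\rho_j\to0$ be positive. Let $\nu_j\to m$ be finitely supported probability measures on $X$ with*
$$\log|\operatorname{supp}\nu_j|=o(\log1/\rho_j).$$
*Suppose that, for each generator $s$, the measures $\pi_j(s)\nu_j$ and $\nu_j$ have a coupling in which the two points are within distance $\rho_j$ with probability $1-o(1)$. Then $\Lambda$ is arithmetic and $\pi(\mathbb F)$ has a finite orbit on $X$.*

*Proof.* We often omit the index $j$. Put $Z=\operatorname{supp}\nu$. Choose integers $n,B\to\infty$ such that
$$\log|Z|=o(n),\qquad N:=Bn=o(\log1/\rho).$$
Write $y\approx y'$ if $\|y-y'\|\le\rho e^{O(N)}$. All implied constants below are uniform. By Liouville's inequality, for large $j$,
$$y\in k,\quad h(y)=O(N),\quad y\approx0\quad\Longrightarrow\quad y=0.\tag{6}$$

For $z\in Z$, let $g_z\in G$ be a representative of least norm. The couplings give measures $\kappa_s$ on $Z\times Z$ of mass $1-o(1)$, with both marginals at most $\nu$. They are carried by pairs $(z,z')$ with $\operatorname{dist}(\pi_j(s)z,z')\le\rho$. Let $\kappa_{s^{-1}}$ be the transpose of $\kappa_s$, and let $S$ be the set of generators and their inverses.

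Call a pair in the support of $\kappa_s$ an *edge labelled $s$*. For each edge, there are $\alpha\in\Lambda$ and $u\in G$ within $O(\rho)$ of the identity such that
$$\pi_j(s)g_z=u\,g_{z'}\alpha.\tag{7}$$
Delete the edges with an endpoint outside a compact set $K_j$, where the $K_j$ exhaust $X$. By tightness this removes mass $o(1)$. If $K_j$ grows slowly enough, every remaining edge satisfies $\|g_z^{\pm1}\|,\|g_{z'}^{\pm1}\|\le e^B$ and $h(\alpha)\le B$.

**Step 1: most pairs can follow many common words.** On $Z^2$ define the substochastic kernel
$$\mathcal K\big((z_1,z_2),(z_1',z_2')\big)=\frac1{|S|}\sum_{s\in S}\frac{\kappa_s(z_1,z_1')\,\kappa_s(z_2,z_2')}{\nu(z_1)\,\nu(z_2)}.$$
It is reversible for $\nu^{\otimes2}$, and $r=\mathcal K1$ satisfies $\int r\,d\nu^{\otimes2}\to1$.

The Markov chain $(\mathbf z_t)$ with kernel $\mathcal K/r$ on $\{r>0\}$ preserves $r\nu^{\otimes2}$. Also $\mathcal K^n1(\mathbf z)=\mathbb E_{\mathbf z}\prod_{t<n}r(\mathbf z_t)$. Jensen's inequality gives
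$$\int(-\log\mathcal K^n1)\,r\,d\nu^{\otimes2}\le n\int(-r\log r)\,d\nu^{\otimes2}=o(n).$$
So $\mathcal K^n1\ge e^{-o(n)}$ uniformly on a set of pairs of measure $1-o(1)$. Call these pairs *good*.

Fix a good pair $(z_1,z_2)$. The number $\mathcal K^n1(z_1,z_2)$ is at most the proportion of words in $S^n$ that label both a path from $z_1$ and a path from $z_2$. There are only $e^{o(n)}$ possible pairs of endpoints. So there are $y_1,y_2\in Z$ and a set $\mathcal S\subset S^n$ of proportion $e^{-o(n)}$ such that
$$\pi_j(w)g_{z_i}\approx g_{y_i}\lambda_{i,w},\qquad\lambda_{i,w}\in\Lambda,\qquad h(\lambda_{i,w})\le N\tag{8}$$
for $w\in\mathcal S$ and $i=1,2$. This follows by multiplying the relations (7) along the paths.

**Step 2: the relative position of a good pair is nearly rational.** Put $q=g_{z_1}^{-1}g_{z_2}$ and $q'=g_{y_1}^{-1}g_{y_2}$. We show that $q\approx\hat q$ for some $\hat q\in G_k$ of height $O(N)$.

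Consider the following linear system over $k$, in two unknown matrices $Q,Q'$:
$$\lambda_{1,w}Q=Q'\lambda_{2,w}\qquad(w\in\mathcal S).$$
By (8), $(q,q')$ is an approximate solution, and its norm is bounded below. So every minor of size $2D^2$ is $\approx0$. These minors have height $O(N)$, so they vanish by (6). Cramer's rule gives a nonzero exact solution $(Q,Q')$ over $k$ of height $O(N)$. Normalize it so that its largest entry is $1$.

Put $Y=g_{z_1}Qg_{z_2}^{-1}$ and $Y'=g_{y_1}Q'g_{y_2}^{-1}$. By (8),
$$\pi_j(w)Y\pi_j(w)^{-1}\approx Y'\qquad(w\in\mathcal S).\tag{9}$$
Let $Y_0,Y_0'$ be the traceless parts of $Y,Y'$. By Schur's lemma, the conjugation action of $G$ on traceless matrices has no nonzero fixed vector. Apply (F4a) to this action and the uniform measure on the family $\pi(S)$. The inequality persists for $\pi_j$, with $1/2$ in place of $1/3$.

By iteration and Markov's inequality, any fixed vector has its norm at least doubled by $\pi_j(w)$ for all but a proportion $Ce^{-cn}$ of the words $w\in S^n$. The same holds for $\pi_j(w)^{-1}$. Since $\mathcal S$ has proportion $e^{-o(n)}$, relation (9) gives
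$$2\|Y_0\|\le\|Y_0'\|+\rho e^{O(N)},\qquad2\|Y_0'\|\le\|Y_0\|+\rho e^{O(N)}.$$
Hence $Y_0\approx0$ and $Y_0'\approx0$. Relation (9) also gives $\operatorname{tr}Y\approx\operatorname{tr}Y'$. So $(Q,Q')\approx\zeta\,(q,q')$ for a scalar $\zeta$, and the normalization gives $|\zeta|^{\pm1}\le e^{O(N)}$.

Choose basis vectors $e,e'$ of $\mathfrak g_k$ with $[e,e']\ne0$. Since $q$ is an automorphism, $[Qe,Qe']\approx\zeta\,Q[e,e']$. Also $\|Q[e,e']\|\ge e^{-O(N)}$. Dividing suitable coordinates gives $\hat\zeta\in k$ of height $O(N)$ with $\hat\zeta\approx\zeta$.

Put $\hat q=Q/\hat\zeta$, so that $\hat q\approx q$. The equations expressing that $\hat q$ preserves the bracket hold approximately, and hence exactly by (6). So $q^{-1}\hat q$ is an automorphism close to the identity. Therefore $\hat q\in G_k$.

**Step 3: passing to exact data.** By Fubini's theorem and tightness, there is $z_*\in Z$ in a fixed compact set such that $(z_*,z)$ is good for a set $Z'$ of points $z$ of measure $1-o(1)$. Put $g_*=g_{z_*}$. For $z\in Z'$, Step 2 gives $q_z\in G_k$ of height $O(N)$ with $q_z\approx g_*^{-1}g_z$.

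For an edge $(z,z')$ within $Z'$ labelled by a generator $s$, relation (7) gives
$$g_*^{-1}\pi_j(s)g_*\approx q_{z'}\alpha q_z^{-1}.$$
The right side lies in $G_k$ and has height $O(N)$. By (6), it does not depend on the edge. Call it $\pi_j'(s)$. This defines a homomorphism $\pi'_j:\mathbb F\to G_k$, and along every such edge we have the exact identity
$$\pi_j'(s)\,q_z\Lambda=q_{z'}\Lambda.$$

Let $\eta_j$ be the normalized image of $\nu|_{Z'}$ under $z\mapsto q_z\Lambda$. The last identity gives $\|\pi_j'(s)\eta_j-\eta_j\|\to0$. Along a subsequence, $g_*$ converges to some $g\in G$. Then $\pi'_j\to g^{-1}\pi g$ and $\eta_j\to g^{-1}m=m$. Proposition 6 completes the proof. ∎

## 6. Nonconcentration and the proof of Theorem 1

Suppose that $(\Lambda,\mu)$ is not exceptional. Then $W$ is finite by Theorem 2. Let $V$ be the function in (F4b).

**Proposition 8.** *There is $A\ge2$ such that, for all $x,y\in X$ and $n\ge0$,*
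$$(\mu^n*\delta_x)\big(B(y,e^{-An})\big)\le A\,V(x)\,e^{-n/A}.$$

*Proof.* Suppose not. For each integer $j\ge2$, choose $x,y,n$ that violate the inequality with $A=j$. Then $n\to\infty$ as $j\to\infty$.

Let $s_1,\dots,s_n$ be independent with law $\mu$, and put $z_t=s_t\cdots s_1x$. The event $\{z_n\in B(y,e^{-jn})\}$ has probability $p>jV(x)e^{-n/j}$. Condition on this event. Let $\nu_t$ be the conditional law of $z_t$, and let $\bar\nu$ be the average of the $\nu_t$ over $n/2\le t<n$.

**Step 1: the measures $\bar\nu$ are tight in $X\setminus W$.** Fix $\delta>0$ and $a'\in(a,1)$. Choose $M$ with $(1+b/M)(a')^\delta<1$, and put $U=V+M$. Then $PU\le(1+b/M)U$ everywhere. If $R$ is large, also $PU\le a'U$ on $\{V>R\}$.

Let $J_t$ be the number of $i<t$ with $V(z_i)>R$. For the unconditioned walk,
$$U(z_t)(1+b/M)^{-t}(a')^{-J_t}$$
is a supermartingale. Hence $\Pr(J_n\ge\delta n)\le CV(x)e^{-cn}$, with $C,c>0$ independent of $j$. This is $o(p)$. So $\bar\nu\{V>R\}\le2\delta+o(1)$, as required.

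**Step 2: entropy.** All laws in this step are conditional laws. Let $D_t$ be the relative entropy of the law of $(z_t,s_{t+1})$ with respect to $\nu_t\otimes\mu$. The chain rule and convexity give
$$\sum_{t<n}D_t\le\log(1/p)\le n/j.\tag{10}$$
Also, the mutual information of $z_t$ and $s_{t+1}$ is at most $D_t$.

Put $r_t=e^{-jt}$. Let $L$ be a common Lipschitz constant for the elements of $\operatorname{supp}\mu$ and their inverses. We construct a partition $\mathcal P_t$ of $X$ as follows. Enumerate a maximal $r_t$-separated set, and choose $r\in[r_t,2r_t]$. Assign each point to the first centre within distance $r$ of it.

The cells have diameter at most $4r_t$. By lifting to $G$, we see that a ball of radius $4r_t$ contains $O(1)$ centres. So if $r$ is uniformly distributed, a given closed ball of radius $4Lr_{t+1}$ meets more than one cell with probability $O(e^{-j})$. Fix $r$ so that the ball of this radius about $z_t$ meets more than one cell with probability $O(e^{-j})$.

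Let $\xi_t$ be the cell of $\mathcal P_t$ containing $z_t$. Given $\xi_{t+1}$ and $s_{t+1}$, the point $z_t$ lies in a known set of diameter at most $4Lr_{t+1}$. This set meets $O(1)$ cells of $\mathcal P_t$, and it meets only one except with probability $O(e^{-j})$. Hence the Shannon entropy $H(\xi_t\mid\xi_{t+1},s_{t+1})$ is $O(e^{-j})$.

Let $I_t$ be the mutual information of $\xi_{t+1}$ and $s_{t+1}$. Then
$$H(\xi_{t+1})-I_t=H(\xi_{t+1}\mid s_{t+1})\ge H(\xi_t\mid s_{t+1})-O(e^{-j})\ge H(\xi_t)-D_t-O(e^{-j}).$$
The conditioning gives $H(\xi_n)=O(1)$. Summing over $t$ and using (10), we obtain
$$\sum_{t<n}I_t=o(n),\qquad\max_{t\le n}H(\xi_t)=o(n).\tag{11}$$

Apply Pinsker's inequality to the laws of $(z_t,s_{t+1})$ and $(\xi_{t+1},s_{t+1})$. It gives
$$\int\sum_{E\in\mathcal P_{t+1}}|s\nu_t(E)-\nu_{t+1}(E)|\,d\mu(s)=O\big(\sqrt{D_t}+\sqrt{I_t}\big).$$
Now average over $n/2\le t<n$. We find that $s\bar\nu$ and $\bar\nu$ can be coupled within distance $4e^{-jn/2}$, with a failure probability whose $\mu$-average is $o(1)$.

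By (11) and Markov's inequality, each $\nu_t$ gives mass $1-o(1)$ to a union of $e^{o(n)}$ cells, uniformly in $t$. Move the mass of each of these cells to one of its points, and move the remaining mass to $x_0$. Average over $n/2\le t<n$. This gives a probability measure $\nu^{(j)}$ supported on $e^{o(n)}$ points. The measures $\nu^{(j)}$ have the same weak limits as the measures $\bar\nu$. They also have the coupling property above, with distance $\rho_j=e^{-jn/3}$.

Every neighbourhood of a point $s\in\operatorname{supp}\mu$ has positive measure. So we can choose $s^{(j)}\to s$ such that $s^{(j)}\nu^{(j)}$ and $\nu^{(j)}$ are coupled within distance $\rho_j$ with probability $1-o(1)$. In particular, every weak limit of $\nu^{(j)}$ is $\Gamma_\mu$-invariant. By Step 1 and (F3), $\nu^{(j)}\to m$.

**Step 3: contradiction.** Let $S\subset\operatorname{supp}\mu$ be any finite set generating a Zariski-dense subgroup. Proposition 7 shows that $\Lambda$ is arithmetic and that $\langle S\rangle$ has a finite orbit. In particular, $\langle S\rangle$ is discrete.

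Fix one such set $S_0$, and suppose that $\operatorname{supp}\mu$ is infinite. By compactness, it contains distinct points $s,s'$ with $s^{-1}s'$ arbitrarily close to the identity. The conjugates of $s^{-1}s'$ by words of length at most $\dim G$ in $S_0$ then lie in a Zassenhaus neighbourhood. Their logarithms span $\mathfrak g$ over $\mathbb R$, by irreducibility. Since $\mathfrak g$ is not nilpotent, this contradicts the discreteness of $\langle S_0,s,s'\rangle$.

So $\operatorname{supp}\mu$ is finite. Taking $S=\operatorname{supp}\mu$ shows that $(\Lambda,\mu)$ is exceptional, a contradiction. ∎

*Proof of Theorem 1.* We again allow $G$ to have finite centre. In the non-exceptional case, the function $V$ and Proposition 8 lift from the adjoint quotient.

Put $N=\lfloor n/2\rfloor$, $\delta=e^{-N}$ and $\nu=\mu^N*\delta_x$. Suppose first that $V(x)\le a^{-N/2}$. Then $P^tV(x)=O(1)$ for $t\ge N/2$. For $\rho\in[\delta,1)$, apply Proposition 8 to the last $t=\lfloor|\log\rho|/A\rfloor\le N/2$ steps. This gives
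$$\nu(B(y,\rho))\le Ae^{-t/A}P^{N-t}V(x)=O(\rho^{1/A^2}).$$
So, for large $n$, (F5) applies with $\kappa=1/(2A^2)$. Since $\nu(V)=O(1)$, the term $\nu\{\operatorname{inj}\le\delta^\varepsilon\}$ is exponentially small. We obtain
$$\mathcal W_\beta(\mu^n*\delta_x,m)\le CV(x)e^{-cn}.\tag{12}$$
If $V(x)>a^{-N/2}$, or if $n$ is bounded, then (12) is trivial after adjusting the constants. This proves (1). Since $W$ is finite, $W_{R^A}=W$ for all $R\geq 2$ when $A$ is large. So (1) implies the first assertion of the theorem.

Now let $(\Lambda,\mu)$ be exceptional, and let $g\Lambda$ have finite orbit. Then $\Gamma_\mu$ is discrete, so $\mu$ is finitely supported. As in the proof of Theorem 2, the adjoint image of $g^{-1}\Gamma_\mu g$ lies in $G_k$. Thus the conjugate measure $g^{-1}\mu g$ is algebraic with respect to $\Lambda$, and the assertion for it is [BH2, Theorem 1.3]. Translation by $g$ is bi-Lipschitz on $X$, so the assertion for $\mu$ follows. ∎

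## 7. Abelian covers

We prove Theorem 3 by combining (12) with the spectral method of Nagaev and Guivarc'h [HH].

The drift cocycle $\partial\omega(g,x)=\omega(gx)-\omega(x)$ descends to $G\times X$. It is bounded and Lipschitz in $x$, uniformly for $g$ in a compact set. As observed in [B], its mean over $X$ is a homomorphism $G\to\mathbb R^d$, and hence vanishes. For $\theta\in[-\pi,\pi]^d$, put
$$P_\theta\varphi(x)=\int e^{i\theta\cdot\partial\omega(g,x)}\varphi(gx)\,d\mu(g).$$
For a compactly supported Lipschitz function $f$ on $\tilde X$, define a function on $X$ by $f_\theta(x)=\sum_af(x+a)e^{-i\theta\cdot\omega(x+a)}$. Fourier inversion gives
$$P^nf(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{i\theta\cdot\omega(x)}P_\theta^nf_\theta(x)\,d\theta.\tag{13}$$

**Spectrum on $L^2(X)$.** The operator $P_\theta$ is the $\mu$-average of the unitary representation induced from the character $\theta$ of $\Lambda$. The representation $L^2_0(X)$ has no almost invariant vectors [Be]. Neither does the induced representation when $\theta\ne0$. Indeed, the moduli of almost invariant unit vectors would tend to $1$ in $L^2(X)$. After smoothing, the vectors would then have a nonzero invariant limit, which is impossible.

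By Shalom [S, Theorem C], the $\mu$-average of a unitary representation of $G$ without almost invariant vectors has spectral radius less than one. So $P_\theta^n$ decays exponentially on $L^2(X)$, uniformly for $\theta$ away from $0$. Near $0$, $P_\theta$ has a simple leading eigenvalue
$$\lambda(\theta)=1-\tfrac12q(\theta)+O(|\theta|^3),$$
and the rest of its spectrum lies in a fixed disc of radius less than one. Here
$$q(\theta)=\iint\big(\theta\cdot\partial\omega(g,x)+u(gx)-u(x)\big)^2d\mu(g)\,dm(x),$$
where $u\in L^2_0(X)$ solves $u-Pu=\int\theta\cdot\partial\omega(g,\cdot)\,d\mu(g)$. If $q(\theta)=0$, then $P_{t\theta}$ fixes $e^{itu}$ for all small $t$, which forces $\theta=0$. So $q$ is positive definite.

**Proof of assertion 1.** For a bounded Lipschitz function $\varphi$, estimate (12) gives
$$|P_\theta^n\varphi(x)|\le P^n|\varphi|(x)\le\|\varphi\|_2+CV(x)e^{-cn}\|\varphi\|_{C^{0,1}}.\tag{14}$$
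Put $a_n(\theta)=P_\theta^nf_\theta(x)$ and $l=\lfloor\varepsilon n\rfloor$, with $\varepsilon>0$ small. Apply (14) at time $n-l$, taking $\varphi=P_\theta^lf_\theta$ for $\theta$ away from $0$, and $\varphi=P_\theta^l(P_\theta-\lambda(\theta))f_\theta$ for $\theta$ near $0$. In both cases $\|\varphi\|_2$ decays exponentially in $l$, and $\|\varphi\|_{C^{0,1}}\le Ce^{Cl}$. Hence
$$a_n=O\big(V(x)e^{-c_1n}\big)\ \text{ away from }0,\qquad a_{n+1}-\lambda a_n=O\big(V(x)e^{-c_2n}\big)\ \text{ near }0.\tag{15}$$

Shrink the neighbourhood of $0$ so that $|\lambda|\ge e^{-c_2/2}$ and $|\lambda(\theta)|\le e^{-c|\theta|^2}$ on it. There $\lambda^{-n}a_n$ is bounded and converges exponentially fast, uniformly when $V(x)$ is bounded. For fixed $t$, we have $a_t(\theta)\to P^tf_0(x)$ as $\theta\to0$, uniformly in $x$. Also $P^tf_0(x)\to\tilde m(f)$ as $t\to\infty$, by (12). It follows that
$$a_n(\theta/\sqrt n)\to e^{-q(\theta)/2}\,\tilde m(f),$$
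with a Gaussian dominating function, uniformly when $V(x)$ is bounded. Substituting in (13) proves assertion 1 for Lipschitz $f$. Approximation from above and below extends it to $C_c(\tilde X)$.

**Proof of assertion 2.** For $d\ge3$, apply assertion 1 and the Borel–Cantelli lemma.

Let $d\le2$. Take a nonzero function $f\ge0$ in $C_c(\tilde X)$ whose support avoids the preimage of $W$. Let $(z_n)$ be the walk, and put $S_N=\sum_{n\le N}f(z_n)$ and $b_N=\sum_{n=1}^Nn^{-d/2}$. For every $x$ not above $W$, assertion 1 gives
$$\mathbb E_xS_N\sim\mathcal G(0)\,\tilde m(f)\,b_N.$$
The Markov property and the uniformity of assertion 1 on $\operatorname{supp}f$ give $\mathbb E_xS_N^2\le C_f\,b_N\,\mathbb E_xS_N$. By the Paley–Zygmund inequality, $\Pr_x(S_\infty=\infty)\ge c_f>0$, with $c_f$ independent of $x$. The walk never meets the preimage of $W$. So Lévy's zero–one law shows that this probability is one. Now let the support of $f$ range over a countable base of open sets.

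**Proof of assertion 3.** Here $V$ is bounded, so all the estimates above are uniform on $\tilde X$. Let $\nu$ be a stationary Radon measure. For a fixed nonzero $f\ge0$, assertion 1 gives $P^nf\ge cn^{-d/2}$ on $\{|\omega|\le\sqrt n\}$ for large $n$. Since $\nu(P^nf)=\nu(f)$, we obtain
$$\nu\{|\omega|\le r\}=O(r^d)\qquad(r\ge1).\tag{16}$$

Let $f$ be any compactly supported Lipschitz function, and put $v(a)=\int f(x+a)\,d\nu(x)$. By (16), $\sum_{|a|\le r}|v(a)|=O(r^d)$.

Let $\psi$ be a smooth function on $(\mathbb R/2\pi\mathbb Z)^d$ that vanishes near $0$, and put $f^\psi(x)=\sum_a\hat\psi(a)f(x+a)$. The function $P^nf^\psi$ is given by (13) with the extra factor $\psi(\theta)$. So $\sup|P^nf^\psi|=O(e^{-cn})$ by (15). The steps are bounded and $\hat\psi$ decays rapidly, so also $P^nf^\psi=O(|\omega|^{-d-1})$ on $\{|\omega|\ge Cn\}$. By (16),
$$\sum_a\hat\psi(a)v(a)=\nu(f^\psi)=\nu(P^nf^\psi)\longrightarrow0.$$
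Thus the Fourier transform of $v$ is a distribution supported at $0$, and $v$ is a polynomial. Its growth bound forces it to be constant.

Hence $\nu$ is $\mathbb Z^d$-invariant, and it descends to a finite stationary measure on $X$. By (F3), that measure is a multiple of $m$. ∎
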